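\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ls}{(-\Delta)^s}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[A shooting principle for the fractional Laplacian]{A shooting principle for the fractional Laplacian: uniqueness and exact multiplicity for superlinear and singular problems in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the positive solutions of $\Ls u=\mathcal F(u)$ in a ball of $\R^N$ with zero exterior data, for all $N\ge2$ and $0<s<1$. For convex nondecreasing $f$, we prove that a solution pair $(\lambda,u)$ of $\Ls u=\lambda f(u)$ is determined by the single number $u(0)$, as it is for the radial ordinary differential equation when $s=1$. It follows that the fractional Lane--Emden problem has exactly one positive solution for every subcritical exponent, with no assumption on energy or Morse index. It also follows that the solution sets of the fractional Gelfand, MEMS and Brezis--Nirenberg problems are single curves. For $\mathcal F(u)=u^{-q}+\lambda u^p$, with any $q>0$ and any subcritical $p>1$, we show that there are exactly two solutions when $\lambda$ is small. For $\mathcal F(u)=u^{-q}+\lambda e^u$ we parametrize all solutions. The main tool is a Morawetz type inequality for radial functions that may blow up at the boundary.

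\smallskip
\noindent\textsc{Key words}: fractional Laplacian; singular nonlinearities; uniqueness; exact multiplicity; Green operator; Morawetz inequality.

\smallskip
\noindent\textsc{2020 Mathematics Subject Classification}: 35A02, 35B32, 35J61, 35J75, 35R11.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of nonlocal semilinear equations can be constructed by the same methods as in the local theory. Counting them is much harder, because the precise local results rest on ordinary differential equations. This paper is concerned with the number of solutions of
\begin{equation}\label{eq:main}
\Ls u=\mathcal F(u),\quad u>0\quad\text{in }B,\qquad u=0\quad\text{in }\R^N\setminus B,
\end{equation}
where $B$ is the unit ball of $\R^N$, $N\ge2$, $0<s<1$, and $\mathcal F$ is a convex source term, alone or added to the singular term $u^{-q}$.

For $\mathcal F(u)=u^{-q}$ the comparison principle gives uniqueness, and the main issue is the boundary behavior. See Crandall, Rabinowitz and Tartar \cite{CRT} and Guo, Li and Zhang \cite{GLZ} for the local case, and \cite{AGS,BBMP,Kl} for the nonlocal case. Arora, Nguyen and R\u adulescu \cite{ANR} treated a whole class of operators through their Green kernels. For $\mathcal F(u)=u^{-q}+\lambda f(u)$ they constructed a solution by sub- and supersolutions. When $f$ is superlinear there can be further solutions \cite{AGS,BBMP}, and one would like to know how many. If $f(u)=u^p$, the function $v=\lambda^{1/(p-1)}u$ solves $\Ls v=\epsilon v^{-q}+v^p$, where $\epsilon\to0$ as $\lambda\to0$. So even for small $\lambda$, the count depends on the number of positive solutions of the Lane--Emden equation $\Ls U=U^p$.

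In the local case, positive solutions in a ball are radial \cite{GNN}. Uniqueness for the Cauchy problem then shows that a solution pair $(\lambda,u)$ of $-\Delta u=\lambda f(u)$ is determined by $u(0)$. We call this property the \emph{shooting principle}. It gives the uniqueness theorem of Gidas, Ni and Nirenberg for $f(u)=u^p$, and it is the starting point for the bifurcation diagrams of Joseph and Lundgren \cite{JL} and of Ouyang and Shi \cite{OS}.

In the nonlocal case there is no Cauchy problem. Frank, Lenzmann and Silvestre \cite{FLS} found a substitute in $\R^N$, based on the Hamiltonian monotonicity formula of Cabr\'e and Sire \cite{CS}: a decaying radial solution of a linear equation with a monotone potential is trivial if it vanishes at the origin. They used it to prove uniqueness of ground states. It was later combined with scaling for the plasma problem \cite{CGHMV}, and a related argument was combined with continuation for the Liouville equation on the line \cite{AL}.

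For the Lane--Emden equation in a ball, Dieb, Ianni and Salda\~na \cite{DIS1} proved uniqueness when $s$ or $p$ is close to $1$. Fall and Weth proved it for $N=1$ \cite{FW1}, and for ground states in every dimension \cite{FW2}; see also \cite{DIS2}. The ground state arguments use that a second radial eigenfunction changes sign only once, so they require Morse index one. To our knowledge, uniqueness among all positive solutions has remained open for $N\ge2$, and so has the shooting principle.

\smallskip
\noindent\textbf{Objectives of this paper.} We prove the shooting principle for convex nondecreasing $f$, deduce uniqueness for the Lane--Emden problem, and apply the results to singular equations.

The difficulty is that changing $\lambda$ amounts to moving the boundary. The derivative of a solution with respect to the radius blows up like $h(x)=(1-|x|^2)^{s-1}$, and the monotonicity formula of \cite{CS,FLS} does not apply to such functions. We replace it by the inequality
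\begin{equation}\label{eq:intro}
-\int_0^1(1-r^2)^{1+s}\,\Ls\zeta\;\partial_r\Big(\frac{\zeta}{h}\Big)\,dr\ \ge\ 0,
\end{equation}
valid for sufficiently regular radial $\zeta$ that vanish outside $B$ and satisfy $|\zeta|+|\Ls\zeta|\le Ch$ in $B$. Its proof uses neither an extension problem nor a count of nodal domains. It therefore applies to solutions of any Morse index.

\smallskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:def} fixes the notation and hypotheses, and Section \ref{sec:res} states the results. Section \ref{sec:pre} proves \eqref{eq:intro}. Section \ref{sec:source} contains the shooting principle and the uniqueness theorem. The singular problems are treated in Section \ref{sec:sing}.

\section{Notation, assumptions and examples}\label{sec:def}

\subsection{Functional setting}
Throughout, $N\ge2$, $0<s<1$ and $n=N/2$. We put $\delta(x)=1-|x|$ and extend functions on $B$ by zero. We write $\|\cdot\|$ for the supremum norm and $C_0(B)$ for the continuous functions on $\overline B$ that vanish on $\partial B$. The letters $c,C$ denote positive constants. The Green operator of the restricted fractional Laplacian in $B$ is denoted by $\G$.

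\emph{Radial functions are regarded as functions of $t=|x|^2\in[0,1]$, and a prime on such a function means $d/dt$.} In particular
\[
h(t)=(1-t)^{s-1}.
\]
We write $W^{1,1}$ for the absolutely continuous functions on $[0,1]$. A radial function that is locally Lipschitz in $B$ belongs to $W^{1,1}$ as soon as its derivative in $r=|x|$ is integrable on $(0,1)$.

\begin{definition}
Let $0<A\le\infty$ and let $\mathcal F:(0,A)\to[0,\infty)$ be continuous. A \emph{solution} of \eqref{eq:main} is a positive Borel function $u$ on $B$ such that $\sup u<A$, $\mathcal F(u)\in L^1(B,\delta^s)$ and $u=\G[\mathcal F(u)]$ in $B$.
\end{definition}

These are the bounded weak-dual solutions in the sense of \cite{ANR}. For the nonlinearities considered here, they turn out to be classical and to belong to $C_0(B)$.

\subsection{Assumptions on the source}
The function $f:[0,A)\to[0,\infty)$ is assumed to satisfy:
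\begin{enumerate}[label=(f\arabic*)]
\item $f\in C^1([0,A))\cap C^2((0,A))$, and $\tau f''(\tau)$ is bounded as $\tau\to0$;
\item $f$ is convex, nondecreasing, and positive on $(0,A)$.
\end{enumerate}
There is no growth condition.

\subsection{Examples}
With $A=\infty$ and $p>1$, the assumptions hold for $\tau^p$ (Lane--Emden), $e^\tau$ (Gelfand), $(1+\tau)^p$ (Joseph--Lundgren) and $\tau+\tau^p$ (Brezis--Nirenberg, after multiplying $u$ by a constant). With $A=1$ they hold for the singular MEMS nonlinearity $(1-\tau)^{-q}$, $q>0$.

\section{Main problems and statement of results}\label{sec:res}

We begin with the pure source problem
\begin{equation}\label{P}\tag{$P_\lambda$}
\Ls u=\lambda f(u),\quad u>0\quad\text{in }B,\qquad u=0\quad\text{in }\R^N\setminus B,
\end{equation}
where $\lambda>0$. A solution is \emph{radially nondegenerate} if $w=\G[\lambda f'(u)w]$ has no bounded radial solution $w\not\equiv0$.

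\begin{theorem}[Shooting principle]\label{thm:shoot}
Assume \textup{(f1)--(f2)}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $a\in(0,A)$ there is at most one pair $(\lambda,u)$ solving \eqref{P} with $u(0)=a$.
\item The set $\mathcal A$ of those $a$ for which such a pair $(\lambda(a),u_a)$ exists is open, and $a\mapsto(\lambda(a),u_a)\in\R\times C_0(B)$ is $C^1$ on $\mathcal A$. If $f(0)+f'(0)>0$, then $\mathcal A=(0,A)$.
\item The solution $u_a$ is radially nondegenerate if and only if $\frac{d\lambda}{da}(a)\ne0$.
\end{enumerate}
\end{theorem}

Thus, for the Gelfand, Joseph--Lundgren, Brezis--Nirenberg and MEMS nonlinearities, all solutions of \eqref{P} lie on one curve, with no isolated components and no secondary bifurcations. For the pure power we obtain the following.

\begin{theorem}[Uniqueness]\label{thm:LE}
Let $1<p<\frac{N+2s}{N-2s}$. Then the problem
\begin{equation}\label{LE}
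\Ls U=U^p,\quad U>0\quad\text{in }B,\qquad U=0\quad\text{in }\R^N\setminus B
\end{equation}
has exactly one solution $U$, and $U$ is radially nondegenerate.
\end{theorem}

For $p\ge\frac{N+2s}{N-2s}$ there is no solution \cite{RSP}, so the number of solutions is now known for every $p>1$. The absence of nonradial elements in the kernel of the linearized operator was proved in \cite{FW1}.

Next we add a singular term. For $q>0$ and $A=\infty$, consider
\begin{equation}\label{S}\tag{$S_\lambda$}
\Ls v=v^{-q}+\lambda f(v),\quad v>0\quad\text{in }B,\qquad v=0\quad\text{in }\R^N\setminus B.
\end{equation}
Let $u_*$ denote the solution for $\lambda=0$.

\begin{theorem}[Exact multiplicity]\label{thm:two}
Let $q>0$, $1<p<\frac{N+2s}{N-2s}$ and $f(v)=v^p$. There is $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$, problem \eqref{S} has exactly two solutions $\underline v_\lambda$ and $\overline v_\lambda$. As $\lambda\to0$,
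\[
\underline v_\lambda\to u_*\quad\text{and}\quad\lambda^{\frac1{p-1}}\overline v_\lambda\to U\quad\text{uniformly in }B.
\]
\end{theorem}

The last result has no restriction on $\lambda$.

\begin{theorem}\label{thm:exp}
Let $q>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Assume \textup{(f1)--(f2)} with $A=\infty$, and fix $\lambda>0$. Two solutions of \eqref{S} that agree at the origin coincide.
\item Let $f(v)=e^v$. For every $\kappa>0$ there is exactly one pair $(\lambda,v)$ solving \eqref{S} with $\lambda e^{v(0)}=\kappa$, and it depends continuously on $\kappa$. Hence the set of all solution pairs is homeomorphic to $(0,\infty)$.
\end{enumerate}
\end{theorem}

We do not know whether the count in Theorem \ref{thm:two} remains two up to the extremal value of $\lambda$. Our method is also specific to the restricted fractional Laplacian in a ball, and we make no claim about the other operators of \cite{ANR}.

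\section{Preliminary results and Morawetz type inequalities}\label{sec:pre}

\subsection{Preliminary results}
If $\rho\in L^1(B,\delta^s)$, then $\Ls\G\rho=\rho$ in $B$ in the sense of distributions. We use three further known facts.

\begin{enumerate}[label=(P\arabic*)]
\item The map $\rho\mapsto\G\rho/\delta^s$ is bounded from $L^\infty(B)$ to $C^\alpha(\overline B)$ for some $\alpha>0$ \cite[Theorem 1.2]{RS}. If $\rho\ge0$ is not zero a.e., then $\G\rho\ge c\delta^s$ \cite[Lemma 4.1]{ANR}.
\item Let $D'\Subset D$ be balls, $0\le\beta\le1$ and $0<\beta'<\beta+2s$. If $\Ls y=\rho$ in $D$, then
\[
\|y\|_{C^{\beta'}(D')}\le C\Big(\|y\|_{C^\beta(D)}+\|\rho\|_{C^\beta(D)}+\int_{\R^N}\frac{|y|\,dx}{(1+|x|)^{N+2s}}\Big),
\]
where $C^0$ is read as $L^\infty$ \cite[Corollaries 2.4 and 2.5]{RS}.
\item If $\rho\in L^1(B,\delta^s)$ and $w=\G\rho$, then Kato's inequalities $|w|\le\G[\rho\sign w]$ and $w^+\le\G[\rho\mathbf 1_{\{w>0\}}]$ hold \cite[Proposition 4.5]{ANR}.
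\end{enumerate}
In our uses of (P3), $\rho$ is locally bounded. Both sides are then continuous in $B$, so the inequalities hold at every point.

\begin{lemma}\label{lem:grad}
Let $-1<\gamma<2s$, $\rho\in L^1(B,\delta^s)$ and $y=\G\rho$. Suppose that $|y|\le C\delta^\gamma$, $|\rho|\le C\delta^{\gamma-2s}$ and
\[
|\rho(x)-\rho(\bar x)|\le C\delta(x)^{-2s}\big(|y(x)-y(\bar x)|+\delta(x)^{\gamma-1}|x-\bar x|\big)
\]
whenever $|x-\bar x|\le\delta(x)/2$. Then $y\in C^1(B)$, $|\nabla y|\le C\delta^{\gamma-1}$, and $\Ls y=\rho$ holds pointwise in $B$.
\end{lemma}

\begin{proof}
Fix $x\in B$ and put $d=\delta(x)$, $\tilde y(\xi)=d^{-\gamma}y(x+d\xi)$ and $\tilde\rho(\xi)=d^{2s-\gamma}\rho(x+d\xi)$. In $\{|\xi|<1/8\}$ we have $\Ls\tilde y=\tilde\rho$, both functions are bounded, and
\[
|\tilde\rho(\xi)-\tilde\rho(\bar\xi)|\le C\big(|\tilde y(\xi)-\tilde y(\bar\xi)|+|\xi-\bar\xi|\big).
\]
Since $-1<\gamma<2s$, the integral in (P2) is bounded for $\tilde y$. All these bounds are independent of $x$. Finitely many applications of (P2) on shrinking balls bound $\tilde y$ in $C^1$ near $0$. Then $\tilde\rho$ is Lipschitz near $0$, so $\tilde y$ is $C^{2s+\eta}$ there for some $\eta>0$.
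\end{proof}

The next lemma is known; see \cite{CLL}, and \cite{AGGS} for singular nonlinearities. We include the argument of \cite{CLL} to show that a one-sided Lipschitz condition is enough.

\begin{lemma}\label{lem:sym}
Let $u\in C_0(B)$ be a classical solution of \eqref{eq:main}. Suppose that $\mathcal F(a)-\mathcal F(b)\le C(a-b)$ for $0<b\le a\le\|u\|$. Then $u$ is radial and nonincreasing.
\end{lemma}

\begin{proof}
For $0<\ell<1$, let $H_\ell=\{x_1>\ell\}$, let $x^\ell$ be the reflection of $x$ in $\partial H_\ell$, and put $w_\ell(x)=u(x^\ell)-u(x)$. Suppose that $w_\ell$ has a negative minimum over $\overline{H_\ell}$ at $x$. Then $x,x^\ell\in B$ and $\Ls w_\ell(x)\ge Cw_\ell(x)$. By antisymmetry this gives
\begin{multline*}
\int_{H_\ell}\big(w_\ell(y)-w_\ell(x)\big)\Big(\frac1{|x-y|^{N+2s}}-\frac1{|x-y^\ell|^{N+2s}}\Big)dy\\
+\frac{c\,|w_\ell(x)|}{(x_1-\ell)^{2s}}\le C|w_\ell(x)|.
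\end{multline*}
The integrand is nonnegative, so $x_1-\ell\ge d$ for a fixed $d>0$. Hence $w_\ell\ge0$ in $H_\ell$ for $\ell$ near $1$.

Suppose this fails for some $\ell>0$, and let $\ell_0$ be the supremum of such $\ell$. By continuity $w_{\ell_0}\ge0$ in $H_{\ell_0}$, and the negative minima tend to $0$ along a sequence $\ell\to\ell_0$. The displayed inequality and Fatou's lemma give $w_{\ell_0}\equiv0$. This is impossible, since $\{u>0\}=B$ and $\ell_0>0$. So $w_\ell\ge0$ in $H_\ell$ for all $\ell>0$. The same holds in every direction, which proves the lemma.
\end{proof}

For $\alpha>0$ define the Riemann--Liouville integrals
\[
I_+^\alpha g(t)=\frac1{\Gamma(\alpha)}\int_0^t(t-\tau)^{\alpha-1}g(\tau)\,d\tau,\qquad
I_-^\alpha g(t)=\frac1{\Gamma(\alpha)}\int_t^1(\tau-t)^{\alpha-1}g(\tau)\,d\tau.
\]
They are bounded on $L^1(0,1)$ and on $L^\infty(0,1)$, and adjoint to each other. They preserve $W^{1,1}$, and for $g\in W^{1,1}$,
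\begin{equation}\label{eq:der}
(I_+^sg)'=I_+^sg'+\frac{g(0)}{\Gamma(s)}t^{s-1},\qquad (I_-^sg)'=I_-^sg'-\frac{g(1)}{\Gamma(s)}h.
\end{equation}
We also need the Erd\'elyi--Kober operator
\begin{equation}\label{eq:K}
K\rho(t)=\frac1{\Gamma(s)}\int_0^1(1-\theta)^{s-1}\theta^{n-1}\rho(\theta t)\,d\theta=t^{1-n-s}I_+^s[t^{n-1}\rho](t).
\end{equation}
Factorizations like the following one are classical in the theory of dual integral equations \cite{Sn}.

\begin{lemma}\label{lem:fact}
If $\rho\in L^1(B,\delta^s)$ is radial and locally bounded, then
\begin{equation}\label{eq:fact}
\G\rho=4^{-s}I_-^sK\rho.
\end{equation}
If $\rho\in W^{1,1}$, then $\G\rho\in W^{1,1}$ and, almost everywhere,
\begin{equation}\label{eq:scal}
t(\G\rho)'=4^{-s}I_-^sK[t\rho']+s\,\G\rho-\frac{K\rho(1)}{4^s\Gamma(s)}\,h.
\end{equation}
\end{lemma}

\begin{proof}
For $k=0,1,\dots$ let $\rho_k=\frac{\Gamma(n+s)}{\Gamma(n)}\,{}_2F_1(n+s,-k;n;t)$, a polynomial of degree $k$. Dyda's formula \cite[Theorem 1]{Dy} states that
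\[
\Ls(1-|x|^2)_+^{s+k}=4^s\,\frac{\Gamma(s+k+1)}{k!}\,\rho_k\quad\text{in }B.
\]
Since $K[t^m]=\frac{\Gamma(n+m)}{\Gamma(n+m+s)}t^m$, we have $K\rho_k=(1-t)^k$. Moreover, $I_-^s[(1-t)^k]=\frac{k!}{\Gamma(s+k+1)}(1-t)^{s+k}$. This proves \eqref{eq:fact} for polynomials. At a fixed point of $B$, each side of \eqref{eq:fact} is the integral of $\rho$ against a finite positive measure on $[0,1]$. The two measures have the same moments, so they coincide.

Let $\rho\in W^{1,1}$ and $g=K\rho$. Then $g\in W^{1,1}$ and $tg'=K[t\rho']$. Writing $\tau=t+(\tau-t)$ and integrating by parts, we find
\[
I_-^s[tg']=t\,I_-^sg'+\frac{g(1)}{\Gamma(s)}(1-t)^s-sI_-^sg.
\]
Together with \eqref{eq:der} and the identity $(1-t)^s+th=h$, this gives \eqref{eq:scal}.
\end{proof}

\subsection{Morawetz type inequalities}
The next lemma is the central step. It rests on the following observation: if a convex weight is placed between fractional derivatives of orders $s$ and $1-s$, the resulting first order operator obeys a maximum principle. This yields a pointwise inequality of C\'ordoba--C\'ordoba type \cite{CC}.

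\begin{lemma}\label{lem:key}
Let $j\in\{0,1\}$, $\phi\in W^{1,1}$ and $K_j\phi=(1-t)^jK[(1-t)^{-j}\phi]$. Then $K_j\phi\in W^{1,1}$, $K_1\phi(1)=0$, and
\begin{equation}\label{eq:key}
\int_0^1K_j\phi\;(I_+^s\phi)'\,dt\ \ge\ \frac{\Gamma(n+s)}{2\Gamma(n)\Gamma(s)}\int_0^1(K_j\phi)^2\,dt.
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:Kj}
K_j\phi(t)=\frac1{\Gamma(s)}\int_0^1(1-\theta)^{s-1}\theta^{n-1}\Big(\frac{1-t}{1-\theta t}\Big)^j\phi(\theta t)\,d\theta.
\end{equation}
For $\theta<1$, the quotient $(1-t)/(1-\theta t)$ decreases from $1$ to $0$. Hence $K_j$ is bounded on $W^{1,1}$ and $K_1\phi(1)=0$. By \eqref{eq:der}, both sides of \eqref{eq:key} are continuous on $W^{1,1}$, so we may assume that $\phi\in C^1([0,1])$.

Let $\mu(t)=(1-t)^jt^{1-n}$. Since $n\ge1$, both factors are positive, nonincreasing and convex on $(0,1)$. Therefore
\[
0\le-\mu'(t)\le Ct^{-n},\qquad 0\le\mu''(t)\le Ct^{-n-1}.
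\]
For $0<\tau\le t<1$ define
\[
M(t,\tau)=\frac1{\Gamma(s)\Gamma(1-s)}\int_0^1\mu\big(\theta t+(1-\theta)\tau\big)\,\theta^{-s}(1-\theta)^{s-1}\,d\theta.
\]
Then $M(t,t)=\mu(t)$. Since $\theta t+(1-\theta)\tau\ge\max\{\tau,\theta t\}$, we have
\begin{equation}\label{eq:M}
0\le M\le\tau^{1-n},\qquad 0\le-\partial_\tau M\le C\tau^{-n},\qquad 0\le\partial_t\partial_\tau M\le Ct^{-1}\tau^{-n}.
\end{equation}
For $g\in C^1([0,1))$ put $Y=t^{n+s-1}g$ and
\[
Rg(t)=\mu(t)Y(t)-\int_0^t\partial_\tau M(t,\tau)Y(\tau)\,d\tau.
\]
By \eqref{eq:M} we may differentiate under the integral, and
\begin{equation}\label{eq:Rprime}
(Rg)'(t)=(\mu Y)'(t)-(\partial_\tau M)(t,t)Y(t)-\int_0^t\partial_t\partial_\tau M(t,\tau)Y(\tau)\,d\tau.
\end{equation}
In particular $Rg=O(t^s)$ and $(Rg)'=O(t^{s-1})$ as $t\to0$.

\smallskip
\noindent\textbf{Claim 1:} If $g\ge0$, then $Rg\ge0$. If in addition $g(t_0)=0$ at some $t_0\in(0,1)$, then $(Rg)'(t_0)\le0$.

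The first assertion follows from $\partial_\tau M\le0$. For the second, $Y(t_0)=Y'(t_0)=0$, so only the last term of \eqref{eq:Rprime} remains at $t_0$. That term is nonpositive by \eqref{eq:M}.

\smallskip
\noindent\textbf{Claim 2:} If $\rho\in C^1([0,1))$, then $RK\rho=I_+^s[(1-t)^j\rho]$.

By \eqref{eq:K}, here $Y=I_+^s[t^{n-1}\rho]$. Since $Y(0)=0$, we get $I_+^{1-s}Y'=(I_+^{1-s}Y)'=t^{n-1}\rho$. Fubini's theorem gives
\[
I_+^s[(1-t)^j\rho](t)=I_+^s\big[\mu\,I_+^{1-s}Y'\big](t)=\int_0^tM(t,\tau)Y'(\tau)\,d\tau,
\]
where the last integrand is $O(\tau^{s-1})$. An integration by parts proves the claim, because $M(t,\tau)Y(\tau)=O(\tau^s)$.

\smallskip
Now take $g=K[(1-t)^{-j}\phi]$ and $g_0=K[(1-t)^{-j}]>0$. By Claim 2,
\[
Rg=I_+^s\phi,\qquad (Rg_0)'=(I_+^s1)'=\frac{t^{s-1}}{\Gamma(s)}.
\]
Put $P=R[g^2/g_0]$. Then $P(0+)=0$, and $P\ge0$ by Claim 1. Given $t_0\in(0,1)$, let $m=g(t_0)/g_0(t_0)$ and apply Claim 1 to
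\[
\frac{(g-mg_0)^2}{g_0}=\frac{g^2}{g_0}-2mg+m^2g_0.
\]
Since $t_0$ is arbitrary, we obtain
\begin{equation}\label{eq:CC}
2\,\frac g{g_0}\,(I_+^s\phi)'\ \ge\ P'+\frac{g^2}{g_0^2}\,\frac{t^{s-1}}{\Gamma(s)}\qquad\text{on }(0,1).
\end{equation}
By \eqref{eq:Kj}, the function $E=(1-t)^jg_0=K_j1$ is positive and nonincreasing, with $E(0)=\Gamma(n)/\Gamma(n+s)$. Hence, for $T<1$,
\[
\int_0^TEP'\,dt=E(T)P(T)-\int_0^TE'P\,dt\ge0.
\]
Multiply \eqref{eq:CC} by $E$ and integrate. Since $Eg/g_0=K_j\phi$, this gives
\[
2\int_0^TK_j\phi\,(I_+^s\phi)'\,dt\ge\frac1{\Gamma(s)}\int_0^T\frac{(K_j\phi)^2}{E}\,t^{s-1}\,dt.
\]
Finally use $t^{s-1}/E\ge1/E(0)$ and let $T\to1$.
\end{proof}

Part (i) of the next proposition is a form of the monotonicity formula used in \cite{CS,FLS,FW2}. Part (ii) is the new inequality \eqref{eq:intro}.

\begin{proposition}\label{pro:mor}
There is $c=c(N,s)>0$ such that the following hold for radial $\rho$.
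\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\rho\in W^{1,1}$, then
\[
-\int_0^1\rho\,(\G\rho)'\,dt\ge c\int_0^1(K\rho)^2\,dt.
\]
\item If $|\rho|\le Ch$ and $(1-t)\rho\in W^{1,1}$, then
\[
-\int_0^1(1-t)^{1+s}\rho\,\Big(\frac{\G\rho}{h}\Big)'\,dt\ge c\int_0^1(1-t)^2(K\rho)^2\,dt.
\]
\end{enumerate}
All the integrals converge absolutely.
\end{proposition}

\begin{proof}
Write $g=K\rho$.

(i) By \eqref{eq:fact} and \eqref{eq:der},
\[
-4^s\int_0^1\rho\,(\G\rho)'\,dt=-\int_0^1g'\,I_+^s\rho\,dt+g(1)\,I_+^s\rho(1)=\int_0^1g\,(I_+^s\rho)'\,dt.
\]
Apply Lemma \ref{lem:key} with $j=0$.

(ii) Put $\phi=(1-t)\rho$ and $\chi=(1-t)g=K_1\phi\in W^{1,1}$. Since $h$ is increasing, $|g|\le Ch$. The substitution $\tau=1-\theta(1-t)$ in \eqref{eq:fact} gives the absolutely convergent integral
\[
4^s\,\frac{\G\rho}{h}(t)=\frac1{\Gamma(s)}\int_0^1(1-\theta)^{s-1}\,\frac{\chi(1-\theta(1-t))}{\theta}\,d\theta.
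\]
By Fubini's theorem this function is locally absolutely continuous on $[0,1)$, with derivative
\[
\frac1{\Gamma(s)}\int_0^1(1-\theta)^{s-1}\chi'(1-\theta(1-t))\,d\theta=(1-t)^{-s}I_-^s\chi'(t).
\]
Thus $4^s$ times the left-hand side of (ii) equals
\[
-\int_0^1\phi\,I_-^s\chi'\,dt=-\int_0^1\chi'\,I_+^s\phi\,dt=\int_0^1\chi\,(I_+^s\phi)'\,dt,
\]
where we used $\chi(1)=0$ and $I_+^s\phi(0)=0$. Apply Lemma \ref{lem:key} with $j=1$.
\end{proof}

\section{Pure source problem}\label{sec:source}

\subsection{The linearized equation}
The following result takes the place of uniqueness for the Cauchy problem. What matters for us is that the coefficient $b$ of the boundary singularity is arbitrary.

\begin{proposition}\label{pro:lin}
Let $V\ge0$ be radial, nonincreasing and locally Lipschitz in $B$, with $|\nabla V|\le C/\delta$. Let $b\in\R$ and let $\zeta$ be a radial function such that
\[
|\zeta|\le Ch,\qquad \zeta=\G[V\zeta]+bh\quad\text{in }B,\qquad\zeta(0)=0.
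\]
Then $\zeta\equiv0$ and $b=0$.
\end{proposition}

\begin{proof}
Put $\rho=V\zeta$ and $y=\G\rho=\zeta-bh$. Since $V$ is bounded and $\rho=V(y+bh)$, Lemma \ref{lem:grad} applies with $\gamma=s-1$. It gives $\zeta\in C^1(B)$ and $|\nabla\zeta|\le C\delta^{s-2}$. So the gradient of $(1-|x|^2)\rho$ is $O(\delta^{s-1})$, and $(1-t)\rho\in W^{1,1}$.

Let $\psi=\zeta/h$ and $W=(1-t)^{2s}V$. Then $(\G\rho/h)'=\psi'$ and $(1-t)^{1+s}\rho=W\psi$. The weight $W$ is nonnegative and nonincreasing, and $\psi(0)=0$. Hence, for $T<1$,
\[
-\int_0^TW\psi\psi'\,dt=-\frac12W(T)\psi(T)^2+\frac12\int_0^TW'\psi^2\,dt\le0.
\]
Letting $T\to1$ and using Proposition \ref{pro:mor}(ii), we get $K\rho=0$. By \eqref{eq:fact}, $\zeta=bh$. Evaluating at the origin gives $b=0$.
\end{proof}

\begin{proposition}\label{pro:trans}
Assume \textup{(f1)--(f2)}, let $u$ solve \eqref{P}, and put $V=\lambda f'(u)$. Then $u$ is radial and nonincreasing. If $m\in\R$ and $w$ is a bounded radial function with
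\[
w=\G[Vw]+mu,\qquad w(0)=0,
\]
then $m=0$ and $w\equiv0$.
\end{proposition}

\begin{proof}
By (P1), $u\in C_0(B)$ and $c\delta^s\le u\le C\delta^s$. By Lemma \ref{lem:grad} with $\gamma=s$, the solution is classical and $|\nabla u|\le C\delta^{s-1}$. By Lemma \ref{lem:sym}, it is radial and nonincreasing. It follows from (f2) that $V$ is nonnegative and nonincreasing, and from (f1) that $|\nabla V|\le C|\nabla u|/u\le C/\delta$.

Let $z=tu'=\frac12x\cdot\nabla u$. This function is continuous in $B$, $z(0)=0$ and $|z|\le Ch$. The function $\rho=\lambda f(u)$ lies in $W^{1,1}$ and satisfies $t\rho'=Vz$. Lemma \ref{lem:fact} and continuity give
\[
z=\G[Vz]+su-b_0h\quad\text{in }B,\qquad b_0=\frac{K\rho(1)}{4^s\Gamma(s)}>0.
\]
Consequently $\zeta=w-\frac msz$ satisfies
\[
\zeta=\G[V\zeta]+\frac{mb_0}{s}\,h,\qquad\zeta(0)=0.
\]
By Proposition \ref{pro:lin}, $m=0$ and $w=\zeta=0$.
\end{proof}

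\subsection{Shooting principle and uniqueness}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:shoot}}]
We deform $f$ to a constant while keeping $u(0)$ fixed. Let $X$ be the Banach space of functions $u=(1-t)^s\tilde u$ with $\tilde u\in C([0,1])$, normed by $\|\tilde u\|$. Let $\mathcal O\subset X$ be the open set where $\min\tilde u>0$ and $\|u\|<A$. By (P1), the operator $\G:C([0,1])\to X$ is compact.

For $\vartheta\in[0,1]$, the function $f_\vartheta=(1-\vartheta)f+\vartheta$ satisfies (f1)--(f2). Define the $C^1$ map
\[
\mathcal H(\lambda,u;\vartheta,a)=\big(u-\lambda\G[f_\vartheta(u)],\ u(0)-a\big)\in X\times\R,\qquad(\lambda,u)\in(0,\infty)\times\mathcal O.
\]
By (P1) and Proposition \ref{pro:trans}, its zeros are exactly the solution pairs for $f_\vartheta$ with $u(0)=a$. At a zero, the derivative of $\mathcal H$ with respect to $(\lambda,u)$ is
\[
(\ell,w)\longmapsto\Big(w-\G[\lambda f_\vartheta'(u)w]-\frac\ell\lambda u,\ w(0)\Big).
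\]
This is a compact perturbation of the isomorphism $(\ell,w)\mapsto(w,\ell)$, and it is injective by Proposition \ref{pro:trans}. It is therefore invertible. By the implicit function theorem, near each of its points the zero set is a $C^1$ graph over $(\vartheta,a)$.

Fix $a\in(0,A)$. Let $J=[0,1]$ if $f(0)+f'(0)>0$, and $J=(0,1]$ otherwise. We claim that the zeros with $\vartheta$ in a compact subset of $J$ form a compact set. By convexity,
\[
f_\vartheta(\tau)\ge c_\vartheta\tau\quad\text{on }[0,a],\qquad c_\vartheta=\frac\vartheta a+(1-\vartheta)\Big(\frac{f(0)}a+f'(0)\Big),
\]
and $c_\vartheta>0$ on $J$. Each zero satisfies $0<u\le a$. Testing the equation with the positive first eigenfunction $\varphi_1=\lambda_1\G\varphi_1$ gives $\lambda\le\lambda_1/c_\vartheta$. By the compactness of $\G$, every sequence of such zeros has a subsequence along which $(\vartheta,\lambda,u)$ converges in $J\times\R\times X$. The limit satisfies $u=\lambda\G[f_\vartheta(u)]$ and $0\le u\le a=u(0)$. Hence $\lambda>0$, and $u\in\mathcal O$ by (P1). This proves the claim.

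It follows that the number of zeros of $\mathcal H(\cdot,\cdot\,;\vartheta,a)$ is finite and locally constant in $\vartheta\in J$. For $\vartheta=1$ the only zero is $\lambda=a/\G[1](0)$, $u=\lambda\G[1]$. So there is exactly one zero for each $\vartheta\in J$. Two distinct zeros at $\vartheta=0$ would continue to two distinct zeros for small $\vartheta>0$, which is impossible. This proves (i), and shows that $\mathcal A=(0,A)$ when $0\in J$. The rest of (ii) follows from (i) and the implicit function theorem.

For (iii), let a dot denote $d/da$. Differentiating the equation gives
\[
\dot u=\G[V\dot u]+(\dot\lambda/\lambda)u,\qquad\dot u(0)=1.
\]
If $\dot\lambda=0$, then $\dot u$ is a nontrivial radial element of the kernel. Conversely, let $w\not\equiv0$ be such an element. Proposition \ref{pro:trans}, applied to $w$, gives $w(0)\ne0$. Applied to $w-w(0)\dot u$, it gives $w(0)\dot\lambda=0$. Hence $\dot\lambda=0$.
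\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:LE}}]
Existence is well known: a multiple of a minimizer of the subcritical Sobolev quotient is a solution (see \cite{DIS1,FW2}).

Let $U_1,U_2$ be solutions. Then $U_i/U_i(0)$ solves \eqref{P} with $f(\tau)=\tau^p$ and $\lambda=U_i(0)^{p-1}$, and it equals $1$ at the origin. By Theorem \ref{thm:shoot}(i), the two values of $\lambda$ agree and so do the two normalized functions. Hence $U_1=U_2$.

Let $V=pU^{p-1}$, and let $w=\G[Vw]$ be bounded and radial. Put $m=w(0)/U(0)$. Since $\G[VU]=pU$, the function $\tilde w=w-mU$ satisfies
\[
\tilde w=\G[V\tilde w]+(p-1)mU,\qquad\tilde w(0)=0.
\]
By Proposition \ref{pro:trans}, $m=0$ and $w=\tilde w=0$.
\end{proof}

\section{Applications: singular nonlinearities with a source term}\label{sec:sing}

For every $q>0$, the purely singular problem has a solution $u_*\in C_0(B)$, and
\begin{equation}\label{eq:ustar}
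u_*\ge c\,\delta^{\frac{2s}{1+q}}.
\end{equation}
See \cite{AGS} and \cite[Theorems 3.3 and 3.4]{ANR}. For $\epsilon>0$ put $u_\epsilon=\epsilon^{1/(1+q)}u_*$, so that $u_\epsilon=\G[\epsilon u_\epsilon^{-q}]$.

\begin{lemma}\label{lem:T}
For $\epsilon>0$ and $0\le\sigma\in L^\infty(B)$, the equation $v=\G[\epsilon v^{-q}+\sigma]$ has a unique positive solution $v=T_\epsilon\sigma$ with $v^{-q}\in L^1(B,\delta^s)$. It satisfies
\begin{equation}\label{eq:T}
\max\{u_\epsilon,\G\sigma\}\le T_\epsilon\sigma\le u_\epsilon+\G\sigma,\qquad|T_\epsilon\sigma_1-T_\epsilon\sigma_2|\le\G|\sigma_1-\sigma_2|.
\end{equation}
Moreover, $T_\epsilon$ maps bounded sets to precompact subsets of $C_0(B)$, and it preserves radial symmetry.
\end{lemma}

\begin{proof}
Consider the map $v\mapsto\G[\epsilon\max\{v,u_\epsilon\}^{-q}+\sigma]$ on $C_0(B)$. Its values lie between $\G\sigma$ and $u_\epsilon+\G\sigma$, and they are locally equicontinuous by (P2). So they lie in a compact subset of $C_0(B)$, which can be chosen uniformly for bounded $\sigma$. The map is continuous by dominated convergence, and Schauder's theorem gives a fixed point $v$. By (P3),
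\[
(u_\epsilon-v)^+\le\G[-\sigma\mathbf 1_{\{u_\epsilon>v\}}]\le0.
\]
Thus $v\ge u_\epsilon$, and $v$ solves the equation. Since $\tau^{-q}$ is decreasing, (P3) also gives the second inequality in \eqref{eq:T} for any two solutions. This implies uniqueness, and uniqueness implies the symmetry statement.
\end{proof}

A solution of \eqref{S} satisfies $v=T_1[\lambda f(v)]$, so $v\in C_0(B)$ and $v\ge u_*$. By \eqref{eq:ustar}, $v^{-q}+v^{-q-1}\le C\delta^{-2s}$. Lemma \ref{lem:grad} with $\gamma=0$ and Lemma \ref{lem:sym} now show that
\begin{equation}\label{eq:vreg}
v\text{ is radial and nonincreasing},\qquad v\in C^1(B),\qquad|\nabla v|\le C/\delta.
\end{equation}
Being monotone, $v$ also belongs to $W^{1,1}$.

\subsection{Power source}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:two}}]
Multiplying the unknown by $\lambda^{1/(p-1)}$ transforms \eqref{S} into
\begin{equation}\label{eq:eps}
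v=T_\epsilon[v^p],\qquad\epsilon=\lambda^{\frac{1+q}{p-1}}.
\end{equation}
By \eqref{eq:T}, every solution of \eqref{eq:eps} satisfies
\begin{equation}\label{eq:pert}
0\le v-\G[v^p]\le u_\epsilon.
\end{equation}

\noindent\textbf{Step 1: compactness.} Let $v_k$ solve \eqref{eq:eps} with $\epsilon_k\to0$. Suppose that $M_k=\|v_k\|=v_k(0)\to\infty$. Put $r_k=M_k^{-(p-1)/(2s)}$ and
\[
\tilde v_k(x)=M_k^{-1}v_k(r_kx),\qquad y_k(x)=M_k^{-1}\G[v_k^p](r_kx).
\]
Then $0\le y_k\le\tilde v_k\le1$, and $\|\tilde v_k-y_k\|\to0$ by \eqref{eq:pert}. Also $\Ls y_k=\tilde v_k^p$ in $\{|x|<1/r_k\}$. By (P2), a subsequence converges locally uniformly to a bounded classical solution $y\ge0$ of $\Ls y=y^p$ in $\R^N$, with $y(0)=1$. By the strong maximum principle $y$ is positive, and hence smooth. No such solution exists for $1<p<\frac{N+2s}{N-2s}$ \cite{CLL}.

So $(v_k)$ is bounded. By \eqref{eq:pert} and (P1), a subsequence converges uniformly to some $v\ge0$ with $v=\G[v^p]$. By Theorem \ref{thm:LE}, either $v=0$ or $v=U$. Therefore, for small $\epsilon$, every solution of \eqref{eq:eps} lies in a prescribed neighborhood of $0$ or of $U$.

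\smallskip
\noindent\textbf{Step 2: the solution near $0$.} Choose $\eta>0$ with $p\eta^{p-1}\|\G1\|\le\frac12$; then $\eta<\|U\|$. If $\|u_\epsilon\|\le\eta/2$, it follows from \eqref{eq:T} that $v\mapsto T_\epsilon[v^p]$ is a contraction of $\{v\in C_0(B):0\le v\le\eta\}$. So this set contains exactly one solution, and its norm is at most $2\|u_\epsilon\|$. In the original variables, $\|\underline v_\lambda\|\le2\|u_*\|$, and hence $\|\underline v_\lambda-u_*\|\le C\lambda$ by \eqref{eq:T}.

\smallskip
\noindent\textbf{Step 3: existence near $U$.} On the radial functions in $C_0(B)$, consider the compact maps
\[
\Phi_\epsilon(v)=T_\epsilon[(v^+)^p],\qquad\Phi_0(v)=\G[(v^+)^p].
\]
By Theorem \ref{thm:LE}, $U$ is a nondegenerate fixed point of $\Phi_0$, so its Leray--Schauder index is $\pm1$. Since $\|\Phi_\epsilon(v)-\Phi_0(v)\|\le\|u_\epsilon\|\to0$, each neighborhood of $U$ contains a fixed point of $\Phi_\epsilon$ when $\epsilon$ is small.

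\smallskip
\noindent\textbf{Step 4: uniqueness near $U$.} Suppose that $v_k\ne\hat v_k$ solve \eqref{eq:eps} with the same $\epsilon_k\to0$, and that both sequences tend to $U$. The radial functions $w_k=(v_k-\hat v_k)/\|v_k-\hat v_k\|$ satisfy
\[
w_k=\G[a_kw_k-b_kw_k],
\]
where $a_k$ and $b_k$ are difference quotients of $\tau^p$ and $-\epsilon_k\tau^{-q}$. Thus $a_k\to pU^{p-1}$ uniformly, $b_k\ge0$, and $b_k\to0$ locally uniformly in $B$. By (P3),
\[
|w_k|\le\G[a_k|w_k|]\le C\delta^s.
\]
Together with (P2), this shows that a subsequence converges uniformly to a radial $w\in C_0(B)$ with $\|w\|=1$ and $\Ls w=pU^{p-1}w$ in $B$. By the maximum principle, $w=\G[pU^{p-1}w]$. This contradicts Theorem \ref{thm:LE}.

Steps 1--4 prove the theorem.
\end{proof}

\subsection{General convex and exponential sources}
Both parts of Theorem \ref{thm:exp} rest on the following statement.

\begin{proposition}\label{pro:shift}
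Let $F$ satisfy \textup{(f1)--(f2)} with $A=\infty$. For $i=1,2$, let $\tau_i\ge0$ and let $v_i$ solve \eqref{eq:main} with $\mathcal F(v)=v^{-q}+F(v+\tau_i)$. If $v_1(0)+\tau_1=v_2(0)+\tau_2$, then $v_1=v_2$ and $\tau_1=\tau_2$.
\end{proposition}

\begin{proof}
Both solutions satisfy \eqref{eq:vreg}. Put $w=v_1-v_2$ and
\[
\sigma=F(v_1+\tau_1)-F(v_2+\tau_2),\qquad b=q\int_0^1\big(\theta v_1+(1-\theta)v_2\big)^{-q-1}d\theta.
\]
Then $w=\G\rho$ with $\rho=\sigma-bw$. We have $w,\sigma\in W^{1,1}$ and $|\nabla\sigma|\le C/\delta$. The function $b\in C^1(B)$ is positive and nondecreasing in $t$, and it tends to infinity at $\partial B$.

To apply Proposition \ref{pro:mor}(i), we truncate $b$. The function $b_k=\min\{b,k\}$ is Lipschitz on $\overline B$. By (P3) and the Fredholm alternative, there is a unique $w_k\in C_0(B)$ with
\[
w_k=\G\rho_k,\qquad\rho_k=\sigma-b_kw_k.
\]
It is radial, and (P3) gives
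\[
|w_k|\le\G|\sigma|\le C\delta^s,\qquad|w-w_k|\le\G[(b-b_k)|w|].
\]
Since $b|w|=|v_1^{-q}-v_2^{-q}|\le u_*^{-q}$, dominated convergence shows that $w_k\to w$ pointwise and boundedly. Hence $K\rho_k\to K\rho$ on $[0,1)$.

By Lemma \ref{lem:grad} with $\gamma=s$, we have $w_k,\rho_k\in W^{1,1}$. Since $w_k$ vanishes at $t=1$,
\[
\int_0^1b_kw_kw_k'\,dt=-\frac12b_k(0)w_k(0)^2-\frac12\int_0^1b_k'w_k^2\,dt\le0.
\]
Proposition \ref{pro:mor}(i) and the equality $\sigma(0)=0$ therefore give
\[
c\int_0^1(K\rho_k)^2\,dt\le-\int_0^1\sigma w_k'\,dt=\int_0^1\sigma'w_k\,dt.
\]
Letting $k\to\infty$, with Fatou's lemma on the left, we obtain
\begin{equation}\label{eq:last}
c\int_0^1(K\rho)^2\,dt\le\int_0^1\sigma'w\,dt=-\int_0^1\sigma w'\,dt.
\end{equation}

Now put $y=w+\tau_1-\tau_2$. Then $y(0)=0$ and $\sigma=Vy$, where
\[
V=\int_0^1F'\big(\theta(v_1+\tau_1)+(1-\theta)(v_2+\tau_2)\big)\,d\theta
\]
is continuous, nonnegative and nonincreasing in $t$. The right-hand side of \eqref{eq:last} equals
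\[
-\int_0^1Vyy'\,dt=-\frac12V(1)y(1)^2+\frac12\int_0^1y^2\,dV\le0.
\]
So $K\rho=0$, and $w=0$ by \eqref{eq:fact}. The hypothesis then gives $\tau_1=\tau_2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:exp}}]
For (i), apply Proposition \ref{pro:shift} with $F=\lambda f$ and $\tau_1=\tau_2=0$.

For (ii), let $(\lambda,v)$ and $(\hat\lambda,\hat v)$ be solution pairs with the same $\kappa$, and assume $\lambda\le\hat\lambda$. Proposition \ref{pro:shift}, with $F(\tau)=\lambda e^\tau$, $\tau_1=0$ and $\tau_2=\ln(\hat\lambda/\lambda)$, shows that the pairs coincide.

To prove existence, consider $v\mapsto T_1[\kappa e^{v-\|v\|}]$ on $C_0(B)$. By Lemma \ref{lem:T}, this map is continuous and has precompact range, so it has a fixed point $v$. This function solves \eqref{S} with $\lambda=\kappa e^{-\|v\|}$, and $\|v\|=v(0)$ by \eqref{eq:vreg}. For $\kappa$ in a bounded set, these fixed points lie in a compact subset of $C_0(B)$. Uniqueness then implies that they depend continuously on $\kappa$. The inverse map $(\lambda,v)\mapsto\lambda e^{v(0)}$ is also continuous, which completes the proof.
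\end{proof}

\end{document}
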